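\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,a4wide}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{caveat}[equation]{Caveat}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bff}{\boldsymbol{f}}
\newcommand{\bfh}{\boldsymbol{h}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\cV}{\mathscr{V}}
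\newcommand{\coH}{\mathrm{H}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Betti}{\mathrm{B}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\sfi}{\mathsf{i}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfD}{\mathsf{D}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\let\leq\leqslant
\let\geq\geqslant
\let\ov\overline

\begin{document}
\title[Critical values of regular motives and Bessel moments]{Critical values of regular motives of even weight\\ and determinants of Bessel moments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Deligne's conjecture on critical values, up to an algebraic factor, for all regular motives of even weight over $\QQ$ with compatible $\ell$-adic realizations. We take as an input two comparison theorems announced in December 2026, or else the Tate conjecture. This gives, with the same precision, the formulas of Broadhurst and Roberts for the critical values attached to all odd moments of Kloosterman sums. Without this input, we prove that a power of each critical value is a quotient of periods.
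\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a pure motive over $\QQ$ with rational coefficients, and let $m$ be an integer which is critical for $M$. Deligne's conjecture \cite{Deligne79} predicts that $L(M,m)$ is a rational multiple of a certain minor $c^+(M(m))$ of the period matrix of $M(m)$. The known cases mostly concern motives built from Hecke characters or modular forms, whose periods are automorphic integrals from the start. For a motive given by equations, even a proof that its $L$-function is automorphic does not relate its periods to such integrals.

Bessel moments provide a test case. For an odd integer $k\geq5$, let $L_k(s)$ be the Euler product formed with the $k$-th symmetric power moments of Kloosterman sums. Fres\'an, Sabbah and Yu \cite{FSY22} showed that it is the $L$-function of a motive of rank $(k-1)/2$ and weight $k+1$. Their quadratic relations between periods of connections \cite{FSYa} were designed to study this motive, and they used them in \cite{FSYb} to make Deligne's conjecture explicit for it. Set $r=\lfloor k/4\rfloor$, $r'=\lfloor(k+1)/4\rfloor$, and
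\[
\sfD_k=\det\biggl(\int_0^\infty I_0(t)^{2i}K_0(t)^{k-2i}\,t^{2j-1}\,\rd t\biggr)_{1\leq i,j\leq r},
\]
where $I_0$ and $K_0$ are the modified Bessel functions. The prediction, discovered numerically by Broadhurst and Roberts \cite{Broadhurst16,BR19}, is that the two numbers
\begin{equation}\label{eq:BR}
\frac{L_k\bigl((k+1)/2\bigr)}{\pi^{-rr'}\,\sfD_k}\qquad\text{and}\qquad
\frac{L_k\bigl((k+3)/2\bigr)}{\pi^{r'-rr'}\,\sfD_k}
\end{equation}
are rational. It is known for $k=5$, and so are its analogues for $k=6,8$ (see \cite{Zhou18}). To our knowledge, not even the algebraicity of \eqref{eq:BR} has been obtained for any odd $k\geq7$, although the Galois representation for $k=7$ was identified by Yun \cite{Yun15}.

Our main result (Theorem \ref{th:main}) is the relation
\[
L(M,m)\in\Qb^\times\cdot c^+(M(m))
\]
for every critical integer $m$ and every motive $M$ of even weight which is regular, meaning that its Hodge numbers are at most one, and whose $\ell$-adic realizations are compatible. No automorphy, irreducibility, or condition on the spacing of the Hodge types is required. In particular, the numbers \eqref{eq:BR} are algebraic for all odd $k$ (Corollary \ref{cor:bessel}).

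One step of the proof needs to know that Galois-invariant classes come from Hodge classes, and that the latter are algebraic in de~Rham cohomology. This is provided by the Mumford--Tate conjecture at the prime $2$ and the period conjecture, in the form of Assumption \ref{ass:main}. Results of this form were announced by OpenAI in December 2026 \cite{OAI1,OAI2}. We know these preprints only through the accounts in \cite{Xiang26,Ising26}, so we keep their conclusions as an explicit assumption. The Tate conjecture would serve equally well. Without any such assumption, we prove that a power of $L(M,m)$ is a quotient of periods. Our results fall short of the full conjectures in two further respects: the factor is shown to be algebraic rather than rational, and motives of odd weight, hence even values of $k$, are not treated (Caveat \ref{cav:odd}).

The strategy of comparing Deligne's periods with Petersson norms goes back to Shimura. Harris \cite{Harris97} developed it for regular motives over imaginary quadratic fields, by means of unitary groups and with the Tate conjecture as the bridge between the two kinds of periods. Barrera Salazar and Guerberoff \cite{BG18} combined it with potential automorphy. For a motive over $\QQ$, that method reaches the product of $L(M,m)$ with an odd quadratic twist, but not $L(M,m)$ itself. We use symplectic groups instead. The relation we obtain between the Petersson norm of a Siegel modular form and the periods of its standard motive is the one predicted by Yoshida \cite{Yoshida01}.

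\subsubsection*{Contents and organization of the article}
In Section \ref{sec:periods}, the quadratic relations show that the square of Deligne's period is a Hermitian norm $Q(M)$, which only depends on the Hodge and de~Rham structures of $M$ over~$\Qb$. We then state the theorem and make some reductions.

In Section \ref{sec:petersson}, we attach to $M$ a holomorphic Hilbert--Siegel cusp form over each of several totally real fields, and we express the critical values over these fields through its Petersson norm (Proposition \ref{prop:rallis}). Formulas of this type are classical (see \cite{Shimura00,PSS21} and the references therein). We need vector-valued weights, totally real fields and the point $m=1$ at the same time, and we give a proof by means of a theta lift to a definite orthogonal group.

Section \ref{sec:comparison} identifies the Petersson norm with a power of $Q(M)$. We do not need to determine the Galois representation carried by the cusp form: the congruence relation restricts its weights, and this is enough to recognize a highest weight vector. Section \ref{sec:bessel} deals with Bessel moments. The appendix proves a standard algebraicity property of local integrals.

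\section{Quadratic relations and Deligne's periods}\label{sec:periods}

\subsection{Setting and notation}\label{subsec:setting}
For non-zero complex numbers, $x\sim y$ means $x/y\in\Qb$. The group $\CC^\times/\Qb^\times$ is uniquely divisible, so rational exponents make sense in such relations.

Motives are taken in the sense of Andr\'e \cite{Andre96}, over $\QQ$ and with rational coefficients. We fix a regular motive $M$ of even weight and rank $n$. We suppose that its realizations are \emph{compatible}: for $p$ outside a finite set $S$, the characteristic polynomial of the geometric Frobenius at $p$ on $M_\ell$ has rational coefficients and does not depend on $\ell\neq p$. The set $S$ will be enlarged freely, and $L^S$ denotes an Euler product without the places above $S$.

After a Tate twist, $M$ has weight zero. A polarization is then a non-degenerate symmetric pairing $\langle\cdot,\cdot\rangle:M\otimes M\to\QQ(0)$. The Hodge types are $\pm(a_i,-a_i)$, with
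\[
a_1>\dots>a_g\geq1,\qquad g=\lfloor n/2\rfloor,
\]
together with $(0,0)$ if $n$ is odd. Let $M_\Betti^\pm$ be the eigenspaces of the real Frobenius $F_\infty$, and let $d(m)$ be the dimension of the one with eigenvalue $(-1)^m$. The archimedean factor is
\[
L_\infty(s)=\Gamma_\RR(s+e)^{n-2g}\prod_{i=1}^g\Gamma_\CC(s+a_i),
\]
where $e\in\{0,1\}$ is such that $F_\infty$ acts by $(-1)^e$ on $M^{0,0}$. An integer $m\geq1$ is thus critical if and only if $m\leq a_i$ for all $i$ and, when $n$ is odd, $m\equiv e\bmod2$. In that case $d(m)=n-g$ and $d(1-m)=g$. The other critical integers are the numbers $1-m$.

We use the following theorem of Patrikis and Taylor \cite[Th.\,2.1 and Cor.\,2.2]{PT15}. It applies because $(M_\ell)_\ell$ is pure, regular, and orthogonal with trivial multiplier.

\begin{thm}\label{th:PT}
The semi-simplification of $(M_\ell)_\ell$ is a sum of orthogonal compatible systems $R_i$ of representations of $\Gal(\Qb/\QQ)$, with coefficients in a number field. There is a totally real Galois extension $E'/\QQ$ over which each $R_i$ is attached to a cuspidal automorphic representation. The system is pure at all primes, and $L_\infty(s)L(M,s)$ is meromorphic and satisfies the expected functional equation under $s\mapsto1-s$.
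\end{thm}

\subsection{The main assumption}
Let $Y$ be a smooth projective variety, not necessarily connected, over a number field $K\subset\CC$. Set $H=\coH^*(Y)\oplus\QQ(1)$, and let $\bG\subset\GL(H_\Betti)$ be its Mumford--Tate group, which is connected and reductive.

\begin{assumption}\label{ass:main}
The following holds for every such $Y$.
\begin{enumerate}
\item[(M)]
The image in $\GL(H_\Betti\otimes\QQ_2)$ of any small enough open subgroup of $\Gal(\Qb/K)$ has Zariski closure $\bG_{\QQ_2}$.
\item[(O)]
The Zariski closure over $\Qb$ of the comparison isomorphism $c:H_\dR\otimes\CC\to H_\Betti\otimes\CC$ is the orbit $\bG\cdot c$.
\end{enumerate}
\end{assumption}

The labels are those of \cite[\S1.1]{Ising26}, where the period-orbit assertion is quoted from \cite[Th.\,7.3]{OAI1}; see also \cite[Input 4.2]{Xiang26}. If $t$ is a rational tensor fixed by $\bG$, the function $c'\mapsto c'^{-1}(t)$ is constant on $\bG\cdot c$. Therefore (O) implies:
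\begin{enumerate}
\item[(O$'$)]
The de~Rham component of a rational tensor fixed by $\bG$ is defined over $\Qb$.
\end{enumerate}

\begin{remark}\label{rem:tate}
Apart from Corollary \ref{cor:transc}, the assumption is only used in Proposition \ref{prop:comparison}. What is needed there is a connected reductive group over $\QQ$ which contains the Mumford--Tate group, fixes the algebraic classes, and satisfies (M) and (O$'$). Under the Tate conjecture, including semi-simplicity, the motivic Galois group over $\Qb$ has these properties.
\end{remark}

\subsection{The quadratic period}
Let $\omega_1,\dots,\omega_g$ be a basis of $F^1M_\dR$, regarded in $M_\Betti\otimes\CC$, and let a bar denote conjugation with respect to $M_\Betti\otimes\RR$. We set
\[
Q(M)=\det\bigl(\langle\omega_i,\ov\omega_j\rangle\bigr)_{1\leq i,j\leq g}.
\]
This number is non-zero by the Hodge decomposition. Choose a sign $\varepsilon$ with $\dim M_\Betti^\varepsilon=g$, and let $\sfP$ be the matrix, in rational bases, of the projection $F^1M_\dR\otimes\CC\to M_\Betti^\varepsilon\otimes\CC$.

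\begin{lemma}\label{lem:quadratic}
We have $Q(M)\sim(\det\sfP)^2$, and $c^+(M(m))\sim\pi^{m\,d(m)}Q(M)^{1/2}$ for each critical $m$.
\end{lemma}

\begin{proof}
Write $\omega_i=\omega_i^++\omega_i^-$ according to the orthogonal decomposition $M_\Betti=M_\Betti^+\oplus M_\Betti^-$. Since $F^1$ is isotropic, we have the quadratic relations
\[
\langle\omega_i^+,\omega_j^+\rangle+\langle\omega_i^-,\omega_j^-\rangle=0.
\]
As $\omega_j$ is defined over $\RR$, we have $\ov\omega_j=F_\infty\omega_j$. Hence $\langle\omega_i,\ov\omega_j\rangle=2\varepsilon\langle\omega_i^\varepsilon,\omega_j^\varepsilon\rangle$, which gives the first assertion.

By definition \cite[\S1.7]{Deligne79}, $c^\varepsilon(M)$ is the determinant of $M_\Betti^\varepsilon\otimes\CC\to(M_\dR/F^0)\otimes\CC$. The pairing identifies this map with the transpose of $\sfP$, so $c^\varepsilon(M)\sim\det\sfP$. Next, the determinant of
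\[
(M_\Betti^{-\varepsilon}\otimes\CC)\oplus(F^1M_\dR\otimes\CC)\longrightarrow M_\Betti\otimes\CC
\]
is, up to a rational factor, $c^{-\varepsilon}(M)$ in a de~Rham basis of the target and $\det\sfP$ in a Betti basis. The determinant of the change of basis has a rational square, because the pairing is rational in both bases. So $c^{-\varepsilon}(M)\sim\det\sfP$ as well. We conclude with the formula $c^+(M(m))\sim(2\pi\sfi)^{m\,d(m)}c^\pm(M)$, where $\pm=(-1)^m$ \cite[\S5.1]{Deligne79}.
\end{proof}

\subsection{Statement of the theorem and first reductions}\label{subsec:reductions}

\begin{thm}\label{th:main}
Let $M$ be a regular motive of even weight over $\QQ$ with compatible realizations, and let $m$ be a critical integer.
\begin{enumerate}
\item\label{th:main1}
The value $L(M,m)$ is finite and non-zero, and some positive power of it is a quotient of two periods of varieties over $\Qb$.
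\item\label{th:main2}
Under Assumption \ref{ass:main}, or under the Tate conjecture, $L(M,m)\sim c^+(M(m))$.
\end{enumerate}
\end{thm}

In weight zero, Lemma \ref{lem:quadratic} turns the second assertion into
\begin{equation}\label{eq:goal}
L(M,m)\sim\pi^{m\,d(m)}\,Q(M)^{1/2}.
\end{equation}
The following reductions apply to both assertions. For a critical $m\geq1$, the functional equation gives
\[
\frac{L(M,1-m)}{L(M,m)}\sim\frac{L_\infty(m)}{L_\infty(1-m)}\sim\pi^{-g(2m-1)-m(n-2g)}=\pi^{(1-m)d(1-m)-m\,d(m)},
\]
so it is enough to treat $m\geq1$. By purity, every Euler factor takes a non-zero algebraic value at such a point, and we may replace $L$ with $L^S$.

Let $\psi$ be a Dirichlet character of order at most two with $\psi(-1)=(-1)^m$. Then $L(\psi,m)\sim\pi^m$, which settles the case $g=0$. If $n$ is even, the motive $M\oplus\psi$ is regular, has $m$ as a critical integer, and has the same quadratic period as $M$, while $d(m)$ increases by one. We may therefore suppose that $n$ is odd.

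\section{Critical values and Petersson norms}\label{sec:petersson}

\subsection{Setting, notation, and objectives}
From now on and until the end of the proof of Theorem~\ref{th:main}, we have $n=2g+1\geq3$ and $1\leq m\leq a_g$, and $F_\infty$ acts by $(-1)^m$ on $M^{0,0}$. Thus $d(m)=g+1$. We set
\[
\kappa=g+m,\qquad\chi=\det M.
\]
The character $\chi$ has order at most two, and $\chi(-1)=(-1)^\kappa$.

A totally real field $E$ will be called \emph{admissible} if its degree is even and if the restriction to $E$ of each $R_i$ is attached to a cuspidal representation $\Pi_i$. The $\Pi_i$ are self-dual, pairwise distinct by regularity, and tempered at all finite places \cite{Caraiani12}. The value $L^S(M_E,m)=\prod_iL^S(\Pi_i,m)$ is finite and non-zero. For $m=1$ this follows from \cite{JS76}, since the sign of $F_\infty$ on $M^{0,0}$ prevents any $\Pi_i$ from being the trivial character.

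\begin{lemma}\label{lem:artin}
There exist finitely many admissible fields $E$ and rational numbers $q_E$ such that
\[
\sum_Eq_E\,[E:\QQ]=1\qquad\text{and}\qquad L^S(M,m)\sim\prod_EL^S(M_E,m)^{q_E}.
\]
\end{lemma}

\begin{proof}
Adjoin to the field $E'$ of Theorem \ref{th:PT} the square roots of two odd primes at which all data are unramified. The representations stay cuspidal after this base change. Now $\Gal(E'/\QQ)$ surjects onto $(\ZZ/2)^2$, so each cyclic subgroup has even index. Its fixed field is admissible: each $R_i|_{E'}$ is irreducible for some $\ell$ by \cite[Th.\,1.7]{PT15}, and automorphy then descends along cyclic extensions \cite[Lem.\,1.4]{BLGHT11}.

By Artin's induction theorem, the trivial character of $\Gal(E'/\QQ)$ is a rational combination of characters induced from the trivial characters of cyclic subgroups. Taking degrees gives the first relation. Taking $L$-functions and clearing denominators gives the second one.
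\end{proof}

We fix an admissible field $E$, with ring of adeles $\Ad$, and we set
\[
d=[E:\QQ],\qquad D=d\,g(g+1)/2,\qquad w=d\,(a_1+\dots+a_g).
\]
The goal of this section is to express $L^S(M_E,m)$ by means of a cusp form on the group $G=\Sp_{2g}$ over~$E$.

\subsection{The cusp form attached to the motive}
Let $\rho$ be the representation of $\GL_g$ with highest weight $(a_1+1,a_2+2,\dots,a_g+g)$. We realize it over $\QQ$ in a tensor power of the standard representation, with the induced Hermitian product, and we use the same letter for its $d$-th external tensor power. Let $\mathfrak H$ be the Siegel half-space of degree $g$, with coordinate $\tau=x+\sfi y$.

Let $\cM$ be the space of holomorphic modular forms of weight $\rho$ on $\mathfrak H^d$, for all congruence subgroups $\Gamma\subset G(E)$, and let $\cS$ be the subspace of cusp forms. A form is \emph{arithmetic} if its Fourier coefficients are algebraic. Arithmetic forms define $\Qb$-structures on $\cM$ and $\cS$ which are stable under $G(\Ad_\fin)$ (see \cite[\S10]{Shimura00}). When one of the two forms is cuspidal, we set
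\[
\langle\bfh,\bff\rangle=\frac1{\vol(\Gamma\backslash\mathfrak H^d)}\int_{\Gamma\backslash\mathfrak H^d}\bigl(\rho(y)\bfh,\bff\bigr)\,\frac{\rd x\,\rd y}{\det y^{g+1}}.
\]
The Gauss--Bonnet formula \cite{Harder71} gives
\begin{equation}\label{eq:volume}
\vol(\Gamma\backslash\mathfrak H^d)\sim\pi^D.
\end{equation}
We lift $\bff$ to a vector-valued function on $G(E)\backslash G(\Ad)$ in the usual way, and we denote by $f$ its product with a fixed rational highest weight vector $v_\rho$. All adelic quotients are given volume one. By Schur orthogonality, the $L^2$ product of $h$ and $f$ is a fixed rational multiple of $\langle\bfh,\bff\rangle$.

For a quadratic space $V$ of even dimension over $E$, let $\Omega=\bigotimes\Omega_v$ be the Weil representation of $G(\Ad)\times\Or(V)(\Ad)$ on Schwartz functions on $V(\Ad)^g$. It is taken with respect to the standard additive character of $\QQ$ composed with the trace.

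\begin{prop}\label{prop:form}
There exist a totally positive definite quadratic space $V$ over $E$, of dimension $2\kappa$ and discriminant character $\chi$, and a representation $\sigma=\bigotimes\sigma_v$ occurring with multiplicity one in the discrete spectrum of $G$, with the following properties.
\begin{enumerate}
\item
At each real place, $\sigma_v$ is the holomorphic discrete series of weight $\rho$.
\item
At each finite place, $\sigma_v$ is tempered and is a quotient of $\Omega_v$.
\item
Outside $S$, the Satake parameter of $\sigma_v$ is the class of Frobenius on $M\otimes\chi$.
\end{enumerate}
\end{prop}

\begin{proof}
At a real place, the parameter of $\Pi_i\otimes\chi$ is a sum of distinct irreducible orthogonal representations of the Weil group. So $\Pi_i\otimes\chi$ is of orthogonal type \cite[Th.\,1.4.2]{Arthur13}. Since $M\otimes\chi$ has trivial determinant, $\phi=\boxplus_i(\Pi_i\otimes\chi)$ is a discrete generic parameter for $G$. Its real packets consist of the discrete series with infinitesimal character $(a_1,\dots,a_g)$.

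We normalize local packets by a Whittaker datum defined over $\QQ$. At finite places, let $\sigma_v$ be the member with trivial character. At real places, let $\sigma_v$ be the holomorphic member. The $R_i$ are representations of $\Gal(\Qb/\QQ)$, so the distribution of $a_1,\dots,a_g$ among the $\Pi_i$ is the same at all real places. These places therefore contribute the same quadratic character of the component group of $\phi$. As $d$ is even, the product of all local characters is trivial, and Arthur's multiplicity formula\footnote{We use \cite{Arthur13} as published, with its known reliance on the stabilization of the twisted trace formula.} \cite[Th.\,1.5.2]{Arthur13} shows that $\sigma$ occurs once.

The representations $\sigma_v$ at finite places are generic. A generic tempered representation of $\Sp_{2g}$ has a non-zero theta lift to the quasi-split quadratic space of dimension $2g+2$ determined by $\chi$ and the Whittaker datum, and hence to all larger spaces in the same Witt tower (see \cite[Th.\,4.1]{AG17}, and \cite{GRS97} for the split case). There is thus a binary space $V_0$ over $\QQ$, of discriminant character $\chi$, such that the sum $V_1$ of $V_0$ and $\kappa-1$ hyperbolic planes satisfies (2) at every finite place of $E$.

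Since $\chi(-1)=(-1)^\kappa$, the space $V_1\otimes\RR$ has an even number of negative squares. Replace $V_1\otimes E$ at each real place by the positive definite space. This preserves the determinant and changes the Hasse invariant by the same sign at each of the $d$ places. The product formula still holds, so these local spaces come from a global space $V$.
\end{proof}

\begin{lemma}\label{lem:products}
The representation $\sigma_\fin$ occurs exactly once as a subquotient of $\cM$, and it lies in $\cS$. Fix a non-zero arithmetic form $\bff$ in $\sigma_\fin$. Then $\langle\bfh,\bff'\rangle\in\Qb\cdot\langle\bff,\bff\rangle$ for all arithmetic forms $\bfh\in\cM$ and $\bff'\in\sigma_\fin$.
\end{lemma}

\begin{proof}
The constant term along the Klingen parabolic subgroup embeds $\cM/\cS$ in a representation induced from automorphic forms on $\GL_1\times\Sp_{2g-2}$. Comparing infinitesimal characters shows that every Hecke character of $\GL_1$ which occurs has absolute value $|\cdot|^{\pm a_i}$ for some $i$. No subquotient of $\cM/\cS$ has tempered Satake parameters, and the first assertion follows from Proposition \ref{prop:form}.

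Consequently, $\sigma_\fin\subset\cM$ is defined over $\Qb$. The orthogonal projection onto it is the only equivariant projection, so it is defined over $\Qb$ too. Finally, the Petersson product is an isomorphism from the complex conjugate of $\sigma_\fin$ to its contragredient. Both have $\Qb$-structures, and Schur's lemma shows that this isomorphism respects them up to a scalar.
\end{proof}

\subsection{Computation of the norm of a theta lift}

\begin{prop}\label{prop:rallis}
We have $L^S(M_E,m)\sim\pi^{dm(g+1)+D+w}\,\langle\bff,\bff\rangle$.
\end{prop}

\begin{proof}
For a Schwartz function $\varphi=\bigotimes\varphi_v$ and $f=\bigotimes f_v$ in $\sigma$, consider the function on $\Or(V)(\Ad)$
\[
\Theta(h)=\int_{G(E)\backslash G(\Ad)}\ \sum_{z\in V^g}\bigl(\Omega(\gamma,h)\varphi\bigr)(z)\,\ov{f(\gamma)}\,\rd\gamma.
\]
Since $V$ is anisotropic, the Siegel--Weil formula of \cite{KR88} applies to $\Sp_{4g}\times\Or(V)$, at the point $m-1/2$. Together with the doubling identity of \cite{GPSR87}, it gives the Rallis inner product formula (see also \cite{Li92,GQT14}):
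\begin{equation}\label{eq:rallis}
\|\Theta\|^2=C\cdot\frac{L^S(M_E,m)}{b^S}\cdot\|f\|^2\prod_{v\mid S\infty}Z_v,\qquad C\in\Qb^\times.
\end{equation}
Here the data are unramified outside $S$, and
\[
b^S=L^S_E(\chi,\kappa)\prod_{i=1}^g\zeta_E^S(2\kappa-2i),\qquad
Z_v=\int_{G(E_v)}\langle\Omega_v(\gamma)\varphi_v,\varphi_v\rangle\,\frac{\ov{\langle\sigma_v(\gamma)f_v,f_v\rangle}}{\langle f_v,f_v\rangle}\,\rd\gamma.
\]
These integrals converge absolutely, because $\sigma_v$ is tempered and $\kappa>g$. Schwartz functions are paired by means of self-dual measures. On $G(E_v)$, we give compact open subgroups rational volumes at finite places, and we use the absolute value of the Euler--Poincar\'e measure at real places. The product of these measures gives $G(E)\backslash G(\Ad)$ a rational volume \cite{Harder71}, which is absorbed in $C$. By the theorem of Siegel and Klingen,
\begin{equation}\label{eq:bS}
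b^S\sim\pi^{d\kappa(2g+1)-2D}.
\end{equation}

\emph{Finite places.}
Since $\sigma_v$ is a quotient of $\Omega_v$, the local zeta integral is not identically zero (\cite[Prop.\,11.6]{GQT14}, \cite{Yamana14}). It is sesquilinear in the pair of Schwartz functions and in the pair of vectors of $\sigma_v$. By polarization, we can choose $\varphi_v$ with algebraic values and $f_v$ defined over $\Qb$ so that $Z_v\neq0$. Lemma \ref{lem:local} then gives $Z_v\sim1$. In view of Lemma \ref{lem:products}, we may suppose that $\bff$ is the arithmetic form with these components.

\emph{Real places.}
The representation $\lambda=\rho\otimes\det^{-\kappa}$ is polynomial, since $a_g\geq m$. Its total degree on the $d$ factors is $w+D-dg\kappa$. Choose algebraic orthonormal coordinates on $V$ at each real place. By \cite{KV78}, there is a non-zero pluriharmonic $\GL_g^d$-equivariant polynomial $P$ on $(V\otimes_\QQ\RR)^g$ with values in $\lambda$, and we can take it with algebraic coefficients. Moreover, the function
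\[
\varphi_\infty(z)=(P(z),v_\rho)\,e^{-\pi|z|^2}
\]
generates a copy of $\sigma_\infty$ in which it corresponds to a multiple of $f_\infty$. By Schur orthogonality, $\prod_{v\mid\infty}Z_v$ is the quotient of $\|\varphi_\infty\|^2$ by the formal degree of $\sigma_\infty$. The latter is rational for the Euler--Poincar\'e measure. Computing the Gaussian moments, we obtain
\begin{equation}\label{eq:Zinfty}
\prod_{v\mid\infty}Z_v\sim\pi^{-(w+D-dg\kappa)}.
\end{equation}

\emph{The left-hand side.}
Let $(P_l)$ be a basis, with algebraic coefficients, of the space of polynomials as above. For $h=h_\infty h_\fin$, write $P\circ h_\infty^{-1}=\sum_lc_l(h_\infty)P_l$. The $c_l$ are polynomial functions with algebraic coefficients on the compact group $\Or(2\kappa)^d$, so the Haar integrals of the products $c_l\ov c_{l'}$ are algebraic. The theta series
\[
\boldsymbol\theta_l(\tau)=\sum_{z\in V^g}\varphi_\fin(h_\fin^{-1}z)\,P_l(z)\,e^{\pi\sfi\tr((z,z)\tau)}
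\]
are arithmetic forms in $\cM$, and $\Theta(h)$ is a fixed rational multiple of $\sum_lc_l(h_\infty)\langle\boldsymbol\theta_l,\bff\rangle$. Now $\|\Theta\|^2$ is a finite sum, with rational coefficients, of Haar integrals of $|\Theta(h_\infty h_\fin)|^2$ with respect to $h_\infty$. By Lemma \ref{lem:products}, it lies in $\Qb\cdot\langle\bff,\bff\rangle^2$.

The right-hand side of \eqref{eq:rallis} is non-zero, so $\|\Theta\|^2\sim\langle\bff,\bff\rangle^2$. By \eqref{eq:bS} and \eqref{eq:Zinfty}, the quotient $L^S(M_E,m)/\langle\bff,\bff\rangle$ is then an algebraic multiple of $\pi$ to the power
\[
d\kappa(2g+1)-2D+(w+D-dg\kappa)=dm(g+1)+D+w.\qedhere
\]
\end{proof}

\section{Petersson norms and quadratic periods}\label{sec:comparison}

\subsection{The cusp form as a holomorphic differential}
Choose a level $n_0\geq3$ for $\bff$, and add its prime factors to $S$. Let $X$ be the moduli space over $\QQ$ of principally polarized abelian varieties of dimension $dg$ with real multiplication by the ring of integers of $E$ and a full level $n_0$ structure. It is a Shimura variety of dimension $D$ for the group $G^*$ of $E$-linear symplectic similitudes with rational multiplier. We regard $\bff$ as a form on one component $\Gamma\backslash\mathfrak H^d$ of $X(\CC)$, extended by zero.

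Let $\cA\to X$ be the universal abelian scheme and let $\cE$ be its bundle of invariant differentials. The representation $\mu=\rho\otimes\det^{-g-1}$ is polynomial of total degree $j=w-D$, so it defines over $\Qb$ a direct summand $\cE_\mu$ of $\cE^{\otimes j}$. By the Kodaira--Spencer isomorphism, $\bff$ is a section of $\Omega^D_X\otimes\cE_\mu$. It thus defines a holomorphic $w$-form on the fibre power $\cA^j$, which reads
\[
\omega=(2\pi\sfi)^w\,\bff(\tau)\cdot\rd z^{\otimes j}\wedge\rd\tau
\]
in the standard coordinates. By the $q$-expansion principle \cite{FC90,Lan13}, $\omega$ is algebraic and defined over~$\Qb$. Let $Y$ be a smooth projective compactification of $\cA^j$ over $\QQ$, and let $\eta$ be a K\"ahler form representing an ample class in $\coH^2(Y(\CC),\QQ)$.

\begin{prop}\label{prop:norm}
The form $\omega$ extends holomorphically to $Y$, and
\[
I_E:=\int_{Y(\CC)}\omega\wedge\ov\omega\wedge\eta^{\dim Y-w}\sim\pi^{2w+D}\,\langle\bff,\bff\rangle.
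\]
\end{prop}

\begin{proof}
We first integrate over $\cA^j(\CC)$. The form $\omega\wedge\ov\omega$ is divisible by a volume form of the base. Hence only the restriction of $\eta$ to the fibres matters, and the integral over a fibre $A^j$ only depends on the cohomology class of this restriction. This class is rational and invariant under $\Gamma$. It defines a rational bilinear form on $\coH^1(A)^{\otimes j}$, which is invariant under $G(E\otimes\RR)$ since $\Gamma$ is Zariski dense.

The resulting Hermitian form on $\cE_\mu$ is invariant and, up to a power of $\sfi$, positive definite. As $\mu$ is irreducible, it is a constant multiple of $(\mu(y)\cdot,\cdot)$. The constant is algebraic, because the periods of the forms $\rd z$ are algebraic at $\tau=\sfi\cdot1_g$. The integral is therefore a non-zero algebraic multiple of
\[
\pi^{2w}\int_{\Gamma\backslash\mathfrak H^d}(\mu(y)\bff,\bff)\,\rd x\,\rd y=\pi^{2w}\vol(\Gamma\backslash\mathfrak H^d)\,\langle\bff,\bff\rangle,
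\]
and we apply \eqref{eq:volume}. In particular, the integral is finite. This means that $\omega$ is square integrable for the metric $\eta$, so it extends across the boundary.
\end{proof}

\begin{cor}\label{cor:Lperiod}
We have $L^S(M_E,m)\sim\pi^{dm(g+1)-w}\,I_E$, and $I_E$ is a period of a variety over $\Qb$.
\end{cor}

\begin{proof}
Combine Propositions \ref{prop:rallis} and \ref{prop:norm}. The number $I_E$ is a rational bilinear expression in the periods of $\omega$ and in their complex conjugates.
\end{proof}

\subsection{Eigenvalues of Frobenius}
Let $\cV$ be the local system on $X$ with fibre $\coH^1(A,\QQ)^{\otimes j}$. The Leray spectral sequence identifies $\coH^D(X,\cV)$ with the subspace of $\coH^w(\cA^j)$ on which multiplication by an integer $a$ on any one factor acts by $a$. This subspace contains the class of $\omega$. The class is non-zero, since $\coH^{w,0}(Y)$ injects into $\coH^w(\cA^j,\CC)$.

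Call a prime $p\notin S$ \emph{split} if it is odd, splits completely in $E$, and satisfies $p\equiv1\bmod n_0$ and $\chi(p)=1$. For such a prime, the spherical Hecke algebra of $G(E\otimes\QQ_p)$ is a subalgebra of that of $G^*(\QQ_p)$. Let
\[
N\subset\coH^D(X,\cV)\otimes\Qb
\]
be the space of classes which come from $\coH^w(Y,\Qb)$ and on which, for all split $p$, this subalgebra acts as it does on $\bff$. Then $N\otimes\CC$ contains the class of $\omega$. We fix an isomorphism $\Qb_2\simeq\CC$ over $\Qb$. The space $N\otimes\Qb_2$ is stable under the Galois group, because Hecke correspondences are defined over $\QQ$. Finally, we set
\[
W=\bigl(\textstyle\bigwedge^gM\bigr)^{\otimes d}.
\]

\begin{lemma}\label{lem:congruence}
After enlarging $S$, the following holds for every split prime $p$. If $\alpha$ is an eigenvalue of Frobenius at $p$ on $N$, then $\alpha^2/p^w$ is an eigenvalue of Frobenius at $p$ on $W$.
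\end{lemma}

\begin{proof}
Let $1,\beta_1^{\pm1},\dots,\beta_g^{\pm1}$ be the eigenvalues of Frobenius on $M$. They have absolute value one, and they form the Satake parameter of $\sigma_v$ at each of the $d$ places $v$ above $p$.

The group $G^*$ is split over $\QQ_p$. The congruence relation (\cite[Chap.\,VII]{FC90}, \cite{Wedhorn00}) says that Frobenius, acting on $\coH^D(X,\cV)$, is a root of the Hecke polynomial. Let us triangularize Frobenius and the Hecke algebra of $G^*(\QQ_p)$ simultaneously on $N$. We find that $p^{-D/2}\alpha$ is an eigenvalue, in the tensor product of the $d$ spin representations, of a Satake parameter for $G^*$ lifting that of $\bigotimes_{v\mid p}\sigma_v$.

The central element $p$ acts on $\coH^D(X,\cV)$ by a power of $p$, since $p\equiv1\bmod n_0$. Squaring the spin weights, we obtain
\[
\alpha^2=p^x\prod_{v\mid p}\prod_{i=1}^g\beta_i^{\epsilon_{v,i}}
\]
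for some integer $x$ and some signs $\epsilon_{v,i}$. Classes coming from $Y$ are pure of weight $w$, so $x=w$. For each $v$, the product $\prod_i\beta_i^{\epsilon_{v,i}}$ is an eigenvalue on $\bigwedge^gM$.
\end{proof}

\subsection{Comparison of highest weight vectors}

\begin{prop}\label{prop:comparison}
Under Assumption \ref{ass:main}, we have $I_E^2\sim\pi^{2w}\,Q(M)^d$.
\end{prop}

\begin{proof}
We apply the assumption to the disjoint union of $Y$ and a variety whose cohomology contains a twist of $M$. Let $\nu$ be the character of $\bG$ on $\QQ(-1)$. Let $h$ be the Hodge cocharacter, which acts by $t^a$ on classes of type $(a,b)$. Choose a maximal torus $T\subset\bG_\CC$ containing its image, and a Borel subgroup $B\supset T$ preserving the Hodge filtration.

\emph{The weights of $N$.}
The group $\bG$ acts on the image of $\coH^w(Y)$ in $\coH^w(\cA^j)$, and it preserves $N$ by (M). Let $\Delta_\gamma$ be the characteristic polynomial of $\gamma\in\bG$ on $W$, and consider the closed condition
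\begin{equation}\label{eq:closed}
\Delta_\gamma\bigl(\nu(\gamma)^{-w}\gamma^2\bigr)^{\dim N}=0\quad\text{on }N.
\end{equation}
Take a large Galois number field $K$. Almost all its primes of degree one lie above split primes, so their Frobenius elements satisfy \eqref{eq:closed} by Lemma \ref{lem:congruence}. By Chebotarev's theorem and (M), these elements are Zariski dense in $\bG_{\QQ_2}$. Hence \eqref{eq:closed} holds on all of $\bG$. Restricting it to the irreducible variety $T$, we see that $\xi^2\nu^{-w}$ is a weight of $W$ for every weight $\xi$ of $N$.

\emph{The weight of $\omega$.}
The part of $W$ of Hodge type $(w,-w)$ is the last step of the Hodge filtration. It is the line spanned by
\[
u'=(\omega_1\wedge\dots\wedge\omega_g)^{\otimes d}.
\]
So $B$ acts on $u'$ by a character $\delta$. If $\xi$ is a weight of $N^{w,0}$, then $\xi^2\nu^{-w}$ takes the value $t^w$ at $h(t)$, and it must be equal to $\delta$. This determines $\xi$, since the character group of $T$ is torsion-free. The $B$-stable space $N^{w,0}$ has thus a single weight, and $B$ acts on it by the character $\xi$. As $\coH^{w,0}(Y)$ is $B$-stable and injects into $\coH^w(\cA^j,\CC)$, the group $B$ also acts by $\xi$ on $\omega\in\coH^w(Y,\CC)$.

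Set $U=\coH^w(Y)^{\otimes2}(w)$, and let $u\in U_\dR\otimes\Qb$ be the product of $\omega\otimes\omega$ with the de~Rham generator of $\QQ(w)$. Then $u$ and $u'$ are highest weight vectors of the same weight $\delta$. Since $\bG$ is reductive, there exists
\[
\Phi\in\Hom_\bG(W_\Betti,U_\Betti)\otimes\CC\quad\text{such that}\quad\Phi(u')=u.
\]
By (O$'$), the equation $\Phi(u')=u$ is a linear system with algebraic coefficients, when written in de~Rham bases and in a rational basis of $\Hom_\bG(W_\Betti,U_\Betti)$. We can therefore choose $\Phi$ in $\Hom_\bG(W_\Betti,U_\Betti)\otimes\Qb$.

\emph{The two norms.}
The pairing on $M$ and the pairing $\int_Yx\wedge x'\wedge\eta^{\dim Y-w}$ on $\coH^w(Y)$ induce non-degenerate, rational, $\bG$-invariant pairings on $W_\Betti$ and $U_\Betti$. They satisfy
\[
\langle u',\ov u'\rangle\sim Q(M)^d,\qquad\langle u,\ov u\rangle\sim\pi^{-2w}I_E^2.
\]
Let $\Phi^\dagger$ be the transpose of $\ov\Phi$ for these pairings. The endomorphism $\Phi^\dagger\Phi$ of $W_\Betti\otimes\Qb$ commutes with~$h$, so it preserves the line spanned by $u'$. Its eigenvalue $a$ on this line is algebraic, and
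\[
\langle u,\ov u\rangle=\langle\Phi^\dagger\Phi\,u',\ov u'\rangle=a\,\langle u',\ov u'\rangle.
\]
Both norms are non-zero, whence the result.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:main}]
After the reductions of Section \ref{subsec:reductions}, assertion \eqref{th:main1} follows from Lemma \ref{lem:artin} and Corollary \ref{cor:Lperiod}. For \eqref{th:main2}, Proposition \ref{prop:comparison} (or its variant in Remark \ref{rem:tate}) gives
\[
L^S(M_E,m)\sim\bigl(\pi^{m(g+1)}Q(M)^{1/2}\bigr)^{[E:\QQ]}
\]
for every admissible field $E$. Since $\sum_Eq_E[E:\QQ]=1$, Lemma \ref{lem:artin} yields \eqref{eq:goal}.
\end{proof}

\begin{cor}\label{cor:transc}
Let $M$ be as in Theorem \ref{th:main}, of rank at least two. Under Assumption \ref{ass:main}, all critical values of $L(M,s)$ are transcendental.
\end{cor}

\begin{proof}
In weight zero, $L(M,m)\sim(2\pi\sfi)^{m\,d(m)}\det\sfP$. This is the value at $c$ of a regular function defined over $\Qb$, and by (O) it suffices to see that this function is not constant on $\bG\cdot c$. If $m\neq0$, the weight cocharacter scales it non-trivially, since $d(m)\geq1$. If $m=0$, the element $h(t)$ multiplies it by $t^{a_1+\dots+a_g}$.
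\end{proof}

\begin{caveat}[On odd weights]\label{cav:odd}
For a motive of odd weight, the pairing is alternating, and the quadratic period only determines the product $c^+(M)c^-(M)$. On the automorphic side, the space $V$ has odd dimension and the form $\bff$ has half-integral weight, so it no longer defines a differential form on an algebraic variety. The argument does not extend to this case.
\end{caveat}

\section{Critical values and Bessel moments}\label{sec:bessel}

Let $k\geq5$ be odd, and let $r$, $r'$ and $\sfD_k$ be as in the introduction, so that $r+r'=(k-1)/2$. We use the following results on the motive $M_k$ attached to the $k$-th symmetric power of the Kloosterman connection.
\begin{itemize}
\item
By \cite{FSY22}, $M_k$ is pure of weight $k+1$, its realizations are compatible, and its $L$-function is $L_k(s)$. Its Hodge types are $(a,k+1-a)$ for $a=2,4,\dots,k-1$, each with multiplicity one. Being a pure Nori motive, it is a motive in the sense of Andr\'e \cite{Arapura13}.
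\item
By \cite{FSY22,FSYb}, there are rational bases $(\alpha_i)$ of the dual of its Betti realization and $(\omega_j)$ of its de~Rham realization, with $1\leq i,j\leq r+r'$, such that $\omega_j\in F^{k+1-2j}$ and such that the period matrix is
\begin{equation}\label{eq:besselperiods}
\biggl((\pi\sfi)^i\int_0^\infty I_0(t)^iK_0(t)^{k-i}\,t^{2j-1}\,\rd t\biggr)_{i,j}.
\end{equation}
We have absorbed signs and powers of $2$ in the bases.
\end{itemize}

\begin{cor}[Broadhurst--Roberts formulas for odd $k$]\label{cor:bessel}
For every odd $k\geq5$, a positive power of each critical value of $L_k(s)$ is a quotient of periods. Under Assumption \ref{ass:main}, or under the Tate conjecture,
\[
L_k\Bigl(\frac{k+1}2\Bigr)\sim\pi^{-rr'}\,\sfD_k\qquad\text{and}\qquad
L_k\Bigl(\frac{k+3}2\Bigr)\sim\pi^{r'-rr'}\,\sfD_k.
\]
\end{cor}

\begin{proof}
The motive $M=M_k(r+r'+1)$ has weight zero. We have $g=r$, and $F^1M_\dR$ is spanned by the twists of $\omega_1,\dots,\omega_r$. The $i$-th row of \eqref{eq:besselperiods} is real for even $i$ and purely imaginary for odd $i$, so $F_\infty\alpha_i=(-1)^i\alpha_i$. There are $r$ even indices and $r'$ odd ones. We can therefore compute $\sfP$ with $\alpha_2,\alpha_4,\dots,\alpha_{2r}$. Taking the twist into account, we find
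\[
Q(M)^{1/2}\sim\det\sfP\sim\pi^{r(r+1)-r(r+r'+1)}\,\sfD_k=\pi^{-rr'}\,\sfD_k.
\]

If $k\equiv1\bmod4$, then $r=r'$ and $a_g=1$. If $k\equiv3\bmod4$, then $r'=r+1$ and $a_g=2$, and the twist is even, so that $F_\infty$ acts by $-1$ on $M^{0,0}$. In both cases, the critical integers of $M$ are $0$ and $1$, and $d(1)=r'$. It remains to apply Theorem \ref{th:main}, in the form \eqref{eq:goal}, to $L(M,s)=L_k(s+(k+1)/2)$.
\end{proof}

For $k=7$, the first formula reads
\[
\int_0^\infty I_0(t)^2K_0(t)^5\,t\,\rd t\sim\pi^2L_7(4).
\]
Up to the value of the algebraic constant, this is Broadhurst's conjecture \cite{Broadhurst16} for seven Bessel functions.

\appendix
\section{Algebraicity of local zeta integrals}

We call a function $c:\NN^g\to\CC$ \emph{finite} if its images under all products of the shifts $S_ic(n)=c(n+e_i)$ span a finite-dimensional space. Sums and products of finite functions are finite.

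\begin{lemma}\label{lem:sum}
If $c$ is finite, absolutely summable, and has algebraic values, then $\sum_nc(n)$ is algebraic.
\end{lemma}

\begin{proof}
The $\Qb$-span of the shifts of $c$ is finite-dimensional and consists of summable functions. A summable function fixed by $S_i$ is zero, so $1-S_i$ is bijective on this space. Write $c=\prod_i(1-S_i)c'$ with $c'$ in it. The sum telescopes to $c'(0)$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $v$ be a finite place. If $\varphi_v$ has algebraic values and $f_v$ is defined over $\Qb$, the integral $Z_v$ in \eqref{eq:rallis} is algebraic.
\end{lemma}

\begin{proof}
The Weil representation preserves functions with algebraic values. The normalized product on $\sigma_v$ is algebraic on vectors defined over $\Qb$, as in the proof of Lemma \ref{lem:products}. So the integrand has algebraic values.

Let $K_v$ be the standard maximal compact subgroup, let $\varpi$ be a uniformizer, and let $q$ be the cardinality of the residue field. For $n\in\NN^g$, let $t_n$ be the diagonal element with entries $\varpi^{\pm l_i}$, where $l_i=n_i+\dots+n_g$. By the Cartan decomposition, $Z_v=\sum_nc(n)$, where $c(n)$ is the integral over $K_vt_nK_v$. The function $c$ is absolutely summable and has algebraic values. Since the vectors are smooth, $c$ is a linear combination of finitely many functions
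\[
n\longmapsto\vol(K_vt_nK_v)\cdot\langle\Omega_v(t_n)\varphi,\varphi'\rangle\cdot\ov{\langle\sigma_v(t_n)f,f'\rangle}.
\]
By Lemma \ref{lem:sum}, it is enough to check that the three factors are finite.
\begin{itemize}
\item
The volume is the product of a power of $q$, whose exponent is linear in $n$, with a function of the set $\{i\mid n_i=0\}$.
\item
We may suppose that $\varphi$ and $\varphi'$ are products of functions $\varphi_i$ and $\varphi'_i$ on the $g$ factors of $V_v^g$. The second factor is then the product of the numbers $(\chi(\varpi)q^{-\kappa})^{l_i}\int\varphi_i(\varpi^{l_i}z)\ov{\varphi'_i(z)}\,\rd z$. Each of them is a geometric sequence in $l_i$ for large $l_i$.
\item
Let $J$ be a principal congruence subgroup fixing $f$ and $f'$, and let $e_J$ be the associated projector. By the Iwahori factorization, $n\mapsto e_J\sigma_v(t_n)e_J$ is a representation of the monoid $\NN^g$ on the finite-dimensional space $\sigma_v^J$.\qedhere
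\end{itemize}
\end{proof}

\end{document}
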